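\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\def\ep{\varepsilon}
\def\RR{\mathbb R}
\def\E{\mathcal E}
\def\HH{\mathcal H}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{A uniqueness theorem and a nodal domain theorem for the Lane--Emden $p$-Laplacian on convex planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equation $-\Delta_pu=u^{q-1}$ with zero boundary values on a bounded convex planar domain. For every $p>1$ and every subcritical $q>p$ we prove that it has exactly one positive solution. The domain need not be smooth, symmetric or strictly convex, and nothing is assumed on the energy or the Morse index. For $p=2$ this settles the planar case of the uniqueness conjecture for the Lane--Emden equation. We first show that $u^{1-q/p}$ is convex for every positive solution $u$. The second variation at $u$ is then a mixed volume in $\RR^3$, and a nodal domain argument on the sphere shows that it is nondegenerate. As a consequence, the first eigenvalue of the associated eigenvalue problem is simple and isolated, and second eigenfunctions have exactly two nodal domains.
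\end{abstract}

\section{Introduction}
This paper deals with the operator $\Delta_pu=\dv(|\nabla u|^{p-2}\nabla u)$ on a bounded convex open set $\Omega\subset\RR^2$. We always take $1<p<q<p^*$, where $p^*=2p/(2-p)$ if $p<2$ and $p^*=\infty$ otherwise. A \emph{positive solution} is a weak solution $u\in W^{1,p}_0(\Omega)$ of the Lane--Emden problem
\begin{equation}\label{eq:LE}
-\Delta_pu=u^{q-1},\qquad u>0\quad\text{in }\Omega .
\end{equation}
Up to a constant factor, these are the positive critical points of the Rayleigh quotient $\mathcal R(u)=\|\nabla u\|_p^p/\|u\|_q^p$, so one of them is found by minimization. For $q\le p$ a convexity argument shows that the positive critical point is unique up to a factor on any bounded domain \cite{DS}. For $q>p$ this fails, for example on dumbbells \cite{Dancer}. It is a long-standing conjecture that for $p=2$ uniqueness holds on convex domains. The question goes back to Gidas, Ni and Nirenberg \cite{GNN}, who treated the ball, and the conjecture appears in the work of Kawohl \cite{Kawohl} and Dancer \cite{Dancer}.

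Let us recall what is known in the plane for $p=2$. Uniqueness holds on domains that are symmetric and convex in two orthogonal directions \cite{Dancer,DGP}, and for $q$ close to $2$ \cite{Lin,DGP}. On smooth convex domains it holds for $q$ beyond a threshold depending on the domain, by De Marchis, Grossi, Ianni and Pacella \cite{DGIP} together with the a priori bound of \cite{KS}. For all $q$, Lin \cite{Lin} proved that the \emph{least energy} solution on a smooth convex domain is unique; see also \cite{BF}. Less is known for $p\ne2$. Radial solutions on a ball are unique \cite{AY}, and Brasco and Lindgren \cite{BL} proved uniqueness of the minimizer for $p>2$ and $q$ close to $p$. To our knowledge, for $p\neq 2$ even the analogue of Lin's theorem was open.

Our main result is that \eqref{eq:LE} has exactly one solution, for all $p$, $q$ and $\Omega$ as above. Our second result is that $u^{1-q/p}$ is convex. For $p=2$ it was known that \emph{some} positive solution has this property \cite{Lin,LV}. We prove it for an arbitrary solution, and this is the first half of the uniqueness proof. The arguments are two-dimensional, and we make no claim in higher dimensions.

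One step of the second half resembles the argument by which Tudisco and Hein \cite{TH} extend Courant's theorem to the graph $p$-Laplacian. One cuts a solution along its nodal set and rescales the pieces independently. The energy stays at or below the critical level on the resulting \emph{nodal space}. If there are too many pieces, the minimax principle produces a new solution in that space, and the equation at points where pieces meet forces their coefficients to agree. No global unique continuation is involved. We apply a Courant-type argument to a form on the sphere whose coefficients are only measures (Lemma \ref{lem:positive}), which is what allows us to treat nonsmooth domains and the degenerate operator. We apply the argument of \cite{TH} to the nonlinear eigenvalue problem in Section \ref{sec:nodal}.

Several other ideas have precedents. Comparing a solution at each point with the tangent member of a family of model solutions is the method of G\'alvez and Mira \cite{GM}. We apply it to a potential of the stress tensor, with a model on a strip, and conclude as in the Rad\'o--Kneser--Choquet theorem \cite{Duren}. The construction of the model uses Lin's nondegeneracy argument. The surface in Section \ref{sec:stability} is given by the classical formulas of Lelieuvre. Its discrete counterpart, and the link between mixed volumes and operators with one negative eigenvalue, appear in \cite{Lovasz,Izm}. The kernel of Minkowski's form is studied in general in \cite{SvH}, and our way of bounding it is modelled on Cheng's multiplicity bound \cite{Cheng}.

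Section \ref{sec:prelim} sets up a change of variables and a regularization. In Section \ref{sec:main} we state the main theorems and construct the model solution. Convexity is proved in Section \ref{sec:convex}, and uniqueness in Section \ref{sec:stability}. Section \ref{sec:nodal} contains the application to nodal domains of eigenfunctions.

\section{Preliminaries}\label{sec:prelim}
We write $p'=p/(p-1)$, and $\adj Z=(\tr Z)I-Z$ for a $2\times2$ matrix $Z$. The notation $a\asymp b$ means that $a/b$ lies between two positive constants. A nodal domain of a continuous function is a component of the set where it does not vanish.

We use freely the interior and boundary $C^{1,\alpha}$ estimates \cite{Tolksdorf,Lieberman}, Moser iteration and the Harnack inequality \cite{Trudinger}, and Hopf's lemma \cite{Vazquez}. A positive solution is bounded, belongs to $C^1(\Omega)$, and is real analytic where $\nabla u\ne0$. One-dimensional barriers on supporting half-planes give $u\le C\operatorname{dist}(\cdot,\partial\Omega)$, so $u$ is Lipschitz on $\overline\Omega$. We also need two classical planar facts.
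\begin{enumerate}
\item[F1.] A nontrivial solution of a linear elliptic equation with smooth coefficients on a connected open set vanishes to finite order at each point \cite{HW}. Its lowest Taylor term $h$ is harmonic after a linear change of variables. If $\deg h\ge2$, then $h$ has alternating signs on four rays, and every directional derivative of $h$ is nonzero and changes sign.
\item[F2.] If a continuous function on the sphere, or on a convex planar set, has alternating signs on four arcs issuing from a zero, then three of these arcs lie in distinct nodal domains. This follows from the Jordan curve theorem.
\end{enumerate}
Put $\mathcal B(a,b)=|a+b|^p-|a|^p-p|a|^{p-2}a\cdot b$, so that $\mathcal B(a,b)\asymp(|a|+|b|)^{p-2}|b|^2$. For $u>0$ and $f\ge0$, Picone's identity \cite{AH} reads
\begin{equation}\label{eq:picone}
|\nabla(fu)|^p-|\nabla u|^{p-2}\nabla u\cdot\nabla(f^pu)=\mathcal B(f\nabla u,u\nabla f)\ge0 .
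\end{equation}

Throughout, $u$ and $v$ are related by
\[
v=u^{-1/\beta},\qquad \beta=\frac p{q-p},\qquad n=\beta q=p(\beta+1).
\]
The condition $q<p^*$ says that $n>2$. Fix a smooth radial function $H$ on $\RR^2$ with $D^2H>0$ and $H(\xi)=\beta^p|\xi|^p/p$ for $|\xi|\ge1$. Fix also a radial $\vartheta\in C_c^\infty(\RR^2)$ equal to $1$ on the unit disc. For small $\ep>0$ let
\[
W_0(\xi)=\frac{\beta^p}p|\xi|^p-\frac1q,\qquad W_\ep(\xi)=\ep^pH(\xi/\ep)-\frac1q\vartheta(\ep\xi),
\]
and for $\ep\ge0$ let $I_\ep(u)=\int v^{-n}W_\ep(\nabla v)$. Then $I_0(u)=\int|\nabla u|^p/p-u^q/q$. Writing $W=W_\ep$, we set
\[
\xi=\nabla v,\quad S=D^2v,\quad \eta=\nabla W(\xi),\quad A=D^2W(\xi),\quad B=\xi\cdot\eta-W(\xi).
\]
We call $v>0$ an \emph{$\ep$-solution} if it is a $C^1$ weak solution of the Euler--Lagrange equation of $I_\ep$,
\begin{equation}\label{eq:v}
\dv\eta=nB/v .
\end{equation}
A point is \emph{regular} if $\ep>0$ or $\nabla v\ne0$. Near such a point $v$ is smooth and $\dv\eta=\tr(AS)$.

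Uniformly in $\ep$, the eigenvalues of $A$ are $\asymp(\ep+|\xi|)^{p-2}$ and $B\asymp1+|\xi|^p$. Thus the interior $C^{1,\alpha}$ estimate for $v$ is uniform wherever $v\asymp1$. In terms of $u$, the integrand of $I_\ep$ is $|\nabla u|^p/p+u^qF(\xi)$ with $|F|+(1+|\xi|)|\nabla F|\le C$. Hence Moser iteration, and the Harnack inequality for bounded $u$, are uniform as well. For $\ep>0$ the function $F$ has compact support, so $u$ is $p$-harmonic where $|\xi|>C/\ep$.

\begin{lemma}\label{lem:approx}
Let $u$ be a positive solution, and let $O'\Subset O\Subset\Omega$ be open sets with $\sup_Ou<\frac{q-1}{q-p}\inf_Ou$. For small $\ep>0$ there are $\ep$-solutions on $O'$ which converge to $v$ in $C^1(\overline{O'})$ as $\ep\to0$.
\end{lemma}
\begin{proof}
Choose $0<s_0<s_1<\inf_Ou\le\sup_Ou<s_2<\frac{q-1}{q-p}s_0$, and let $\mathcal K$ consist of the functions $w\in u+W_0^{1,p}(O)$ with $s_1\le w\le s_2$. The function $s^{q-1}/(s-s_0)^{p-1}$ is strictly decreasing on $[s_1,s_2]$. By \eqref{eq:picone} applied to $u-s_0$, every $w\in\mathcal K$ satisfies
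\[
\int_O|\nabla w|^p-|\nabla u|^p\ge\int_O u^{q-1}\,\frac{(w-s_0)^p-(u-s_0)^p}{(u-s_0)^{p-1}}\ge\frac pq\int_Ow^q-u^q,
\]
and the last inequality is strict unless $w=u$. So $u$ is the only minimizer of $I_0$ on $\mathcal K$. Since $I_\ep\to I_0$ uniformly on bounded subsets of $\mathcal K$, minimizers of $I_\ep$ on $\mathcal K$ converge weakly to $u$. They are locally equi-H\"older \cite{GG}, because De Giorgi's truncations preserve $\mathcal K$. Hence the constraints are inactive near $\overline{O'}$ for small $\ep$, and the $C^{1,\alpha}$ estimate applies.
\end{proof}

Equation \eqref{eq:v} is invariant under rotations and under passing to a \emph{homothetic copy} $\tau v((\cdot-a)/\tau)$, with $a\in\RR^2$ and $\tau>0$. Therefore, at regular points, the three components of
\[
N=(\xi,\ x\cdot\xi-v)
\]
solve the linearized equation
\begin{equation}\label{eq:L}
L\psi:=-\dv(v^{-n}A\nabla\psi)-nBv^{-n-2}\psi=0 .
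\end{equation}
The stress tensor $v^{-n}(\xi\otimes\eta-WI)$ is symmetric and divergence free. For smooth solutions this is a direct computation, and it passes to $C^1$ limits, so Lemma \ref{lem:approx} gives it for positive solutions. On a convex domain the adjugate of this tensor is thus the Hessian of a $C^2$ function $\chi$:
\begin{equation}\label{eq:chi}
D^2\chi=PI-v^{-n}\xi\otimes\eta,\qquad P=v^{-n}B\asymp|\nabla u|^p+u^q .
\end{equation}
For $\ep=0$ we have $P=|\nabla u|^p/p'+u^q/q$ and $v^{-n}\xi\otimes\eta=|\nabla u|^{p-2}\nabla u\otimes\nabla u$. At regular points \eqref{eq:v} gives
\begin{equation}\label{eq:gradP}
\nabla P=v^{-n}\big(SA\xi-\tr(AS)\xi\big).
\end{equation}
The next lemma contains versions of the constant rank theorem \cite{CF} and of the uniqueness of the critical point \cite{BMS}.

\begin{lemma}\label{lem:strict}
Let $\ep\ge0$ and let $v$ be a convex $\ep$-solution on a convex domain, with compact sublevel sets. Then $D^2v>0$ at regular points, $v$ has exactly one critical point $x_*$, and $P\le P(x_*)$.
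\end{lemma}
\begin{proof}
The critical set is compact and convex, and it has empty interior by \eqref{eq:v}. So the regular set is connected and dense. Suppose $\det S=0$ at a regular point $x_0$. Then there is $(b,\sigma)\ne0$ in $\RR^2\times\RR$ such that $\psi=(b,\sigma)\cdot N=(b+\sigma x)\cdot\xi-\sigma v$ vanishes at $x_0$ together with its gradient. Necessarily $b+\sigma x_0\ne0$. Since $\nabla\psi=S(b+\sigma x)$, we have $(b+\sigma x)\cdot\nabla\psi\ge0$, and F1 forces $\psi\equiv0$. Evaluating at a minimum point gives $\sigma=0$. Then $b\cdot\nabla v\equiv0$, which is impossible.

The matrix $A$ is diagonal in the frame $(\xi,\xi^\perp)$, so \eqref{eq:gradP} gives $\xi\cdot\nabla P<0$ where $\xi\ne0$. Following gradient lines down to the minimum, we find $P<B(0)(\min v)^{-n}$ off the critical set.

It remains to exclude, for $\ep=0$, that $u$ equals its maximum $M$ on a segment $[-2l,2l]\times\{0\}$. Let $\phi(t)$ be the one-dimensional solution with $\phi(0)=M$ and $\phi'(0)=0$ for small $t\ge0$, extended by $M$ for $t\le0$. The bound on $P$ says that $|\nabla(\phi^{-1}\circ u)|<1$ near, but off, the critical set. Hence $u(x)>\phi(x_2)$ for $|x_1|\le2l$ and $0<x_2\le\rho$, if $\rho\le l^2$ is small. Put $d=x_2-\sigma(x_2+l^2-x_1^2)$. For small $\sigma>0$ we have $\phi(d)\le u$ on the boundary of the rectangle $[-2l,2l]\times[0,\rho]$, while $\phi(d)=M>u$ at interior points near the origin. So $\phi(d)-u$ has a positive interior maximum $m$. There $\nabla\phi(d)=\nabla u\ne0$, and therefore
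\begin{align*}
(\phi(d)-m)^{q-1}\le-\Delta_p\phi(d)&=\phi(d)^{q-1}|\nabla d|^p+|\phi'(d)|^{p-1}\Delta_pd\\
&\le(1-\sigma)\phi(d)^{q-1}+C\sigma|\phi'(2\rho)|^{p-1}.
\end{align*}
But $m\le\phi(d)-\phi(x_2)\le C\sigma|\phi'(2\rho)|$. This is a contradiction for small $\rho$.
\end{proof}

\section{Uniqueness theorem for the Lane--Emden $p$-Laplacian}\label{sec:main}
Our main results are the following.

\begin{theorem}\label{thm:unique}
Let $\Omega\subset\RR^2$ be bounded, open and convex, and let $1<p<q<p^*$. Then \eqref{eq:LE} has exactly one solution in $W_0^{1,p}(\Omega)$.
\end{theorem}

\begin{theorem}\label{thm:convex}
For every positive solution $u$, the function $v=u^{1-q/p}$ is convex. It has exactly one critical point, and $D^2v>0$ at all other points.
\end{theorem}

In particular, the extremal of the embedding $W_0^{1,p}(\Omega)\hookrightarrow L^q(\Omega)$ is unique up to a factor, has all the symmetries of $\Omega$, and has convex level curves. We postpone the proofs and first construct the solution with which all others will be compared.

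\subsection{Convex solutions on ellipses and on the strip}
For $a\ge1$ let $E_a=\{x_1^2/a^2+x_2^2<1\}$. These ellipses increase to the strip $\Sigma=\RR\times(-1,1)$.

\begin{lemma}\label{lem:ellipse}
For small $\ep>0$ and every $a\ge1$ there is an $\ep$-solution $v$ on $E_a$, even in both variables, with $D^2v>0$ and $u=0$ on $\partial E_a$. Moreover
\begin{equation}\label{eq:bounds}
C^{-1}\le u(0)\le C,\qquad|\nabla u|\le C,\qquad\int u^q\le C,
\end{equation}
with $C$ independent of $\ep$ and $a$.
\end{lemma}
\begin{proof}
\emph{The disc.} Let $v(r)$ be the radial $\ep$-solution with $v(0)=1$, and regard $\eta$ as a scalar, so that $\eta'+\eta/r=nB/v$. The function $D=\eta'-\eta/r$ vanishes at $0$ and satisfies
\[
D'+\frac2rD=\frac{v'}v\Big((n-1)D+(n-2)\frac\eta r\Big).
\]
As $n>2$, we get $D\ge0$. Thus $v''>0$ and $\eta\ge cr$. Put $z=rv'/v$. For large $r$, uniformly in $\ep$,
\[
1\le\frac{r\eta'}\eta=\Big(\frac n{p'}+o(1)\Big)z-1,\qquad\frac{rz'}z=(\beta+o(1))z+\frac{p-2}{p-1}.
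\]
The inequality $2\beta p'/n>(2-p)/(p-1)$ is equivalent to $n>2$. Hence $z\ge c$ and $rz'\ge cz^2$ for $r\ge r_0$, and the solution blows up at a radius $R\le C$. By \eqref{eq:gradP}, $P$ is decreasing, so $v\to\infty$ as $r\to R$. Near $R$ the function $u$ is $p$-harmonic and nonconstant, so $u'(R)\ne0$. A homothetic copy solves the problem on $E_1$, with $u$, $|\nabla u|$ and $I_\ep(u)$ at most $C_0$, where $C_0$ does not depend on $\ep$.

This solution has Morse index at most one. Indeed, $-u'$ is a positive solution of the linearized equation in the first angular mode, so all nonradial modes are positive. The radial solution $ru'+\beta u$ has the sign of $v-rv'$, so it has a single zero and Sturm's theorem applies.

\emph{Continuation in $a$.} Call an $\ep$-solution on $E_a$ admissible if it is even in both variables, $u\in C^\infty(\overline{E_a})$, $u=0\ne\nabla u$ on $\partial E_a$, $D^2v>0$, $I_\ep(u)\le C_0$, and the Morse index is at most one. Differentiating the energy of $tv$ at $t=1$ gives $\int v^{-n}\xi\cdot\eta=nI_\ep(u)$, that is, $\int P=(n-1)I_\ep(u)$. This bounds $\int|\nabla u|^p+u^q$. Moser iteration then bounds $u$, and Lemma \ref{lem:strict} bounds $\nabla u$. Testing the equation with $u$ gives $\int|\nabla u|^p\le C\int u^q$, so the Poincar\'e inequality on $\Sigma$ bounds $u(0)=\max u$ from below. Thus admissible solutions satisfy \eqref{eq:bounds}.

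For fixed $\ep$, the set of $a$ having an admissible solution is closed. Indeed, $|\nabla v|\ge(v-v(0))/a$ by convexity, so $u$ is $p$-harmonic in a boundary layer of uniform width. The Harnack inequality, Hopf's lemma and Schauder estimates give compactness in $C^\infty$ up to the boundary. The bound on the index passes to the limit, and $D^2v>0$ does so by Lemma \ref{lem:strict}.

Next, an admissible solution is nondegenerate, by the argument of \cite{Lin}. The linearization of the equation for $u$ has smooth coefficients on $\overline{E_a}$. Let $\psi$ be in its Dirichlet kernel. By Courant's theorem $\psi$ has at most two nodal domains, so $\partial_\nu\psi$ changes sign at most twice along $\partial E_a$. Green's identity with the solutions $(b+\sigma x)\cdot\nabla u+\sigma\beta u$ gives
\[
\int_{\partial E_a}|\nabla u|^{p-1}\,\partial_\nu\psi\ (b+\sigma x)\cdot\nu=0\qquad\text{for all }b,\sigma .
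\]
On an ellipse, $(b+\sigma x)\cdot\nu$ is a fixed positive function times an arbitrary affine function. We can therefore make the integrand nonnegative. So $\partial_\nu\psi\equiv0$, and $\psi\equiv0$ by unique continuation.

The implicit function theorem now continues the solution to slightly larger $a$, preserving the symmetry and the index. The function
\[
\beta u\det D^2u-(\beta+1)\adj(D^2u)\nabla u\cdot\nabla u
\]
is a positive multiple of $\det D^2v$ in $E_a$. On $\partial E_a$ it equals $(\beta+1)|\nabla u|^3$ times the curvature. It is thus positive on $\overline{E_a}$, so $D^2v>0$ persists. Finally $I_\ep(u)$ does not increase with $a$: by Hadamard's formula its derivative is the integral of $-|\nabla u|^p/p'$ against the nonnegative normal velocity. Hence every $a\ge1$ is reached.
\end{proof}

Take $\ep_j\to0$ and let $V_j$ be the $\ep_j$-solution on $E_j$ just constructed. By \eqref{eq:bounds} and the Harnack inequality, a subsequence converges in $C^1_{loc}(\Sigma)$ to a convex $0$-solution $V$, even in both variables. The function $U=V^{-\beta}$ is Lipschitz, vanishes on $\partial\Sigma$ and lies in $L^q$, so it tends to zero at infinity. In particular Lemma \ref{lem:strict} applies to $V$.

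Let $\Pi=\partial_2\chi$ be given by \eqref{eq:chi} for $V$, normalized by $\Pi(0)=0$. It is even in $x_1$ and odd in $x_2$. We define $\Gamma$ by
\begin{equation}\label{eq:Gamma}
\Pi=V^{1-n}\,\Gamma(\nabla V),
\end{equation}
and we define $\Pi_j$ and $\Gamma_j$ from $V_j$ in the same way. Each $\Gamma_j$ is smooth on $\RR^2$, as $\nabla V_j$ is a diffeomorphism onto $\RR^2$. The power $1-n$ is chosen so that \eqref{eq:Gamma} holds, with the same $\Gamma$, for all homothetic copies of $V$.

\begin{lemma}\label{lem:strip}
The map $\nabla V:\Sigma\to\RR^2$ is a homeomorphism, and:
\begin{enumerate}
\item[(i)] $\Gamma$ is continuous, smooth off the origin, $\Gamma(0)=0$, and $\Gamma=o(B^{1-1/n})$ as $|\xi|\to\infty$.
\item[(ii)] $\nabla(V^{n-1}\Pi)$ is nowhere a nonpositive multiple of $e_2$. In particular $\nabla\Gamma\ne0$ off the origin.
\item[(iii)] $\Gamma_j\to\Gamma$ locally uniformly, and on each bounded set $\nabla\Gamma_j\ne0$ for large $j$.
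\end{enumerate}
\end{lemma}
\begin{proof}
Let $m(t)=U(t,0)=\max U(t,\cdot)$. By the Harnack inequality along the axis, the functions $U(t+x_1,x_2)/m(t)$ are precompact in $C^1_{loc}(\overline\Sigma)$. Any limit $w$ as $|t|\to\infty$ is positive and $p$-harmonic, vanishes on $\partial\Sigma$, and has $w^{-1/\beta}$ convex. An interior critical point of $w$ would be a maximum, which is impossible, and $\nabla w\ne0$ on $\partial\Sigma$ by Hopf's lemma. Hence $|\nabla U(t,x_2)|\asymp m(t)$ for large $|t|$. It follows that $m$ decays exponentially. So the strictly convex function $V$ is superlinear, and $\nabla V$ is a homeomorphism onto $\RR^2$.

Since $\Pi(t,0)=0$, it also follows from \eqref{eq:chi} that $|\Pi|\le CP\to0$ as $|x_1|\to\infty$. On $\partial\Sigma$ we have $\partial_1\Pi=-|\nabla U|^{p-2}\partial_1U\partial_2U=0$. Therefore $\Pi=0$ on $\partial\Sigma$, while $P>0$ there. Thus $\Gamma/B^{1-1/n}=\Pi/P^{1-1/n}$ tends to zero as $x$ leaves the compact subsets of $\Sigma$. This proves (i).

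By \eqref{eq:chi}, $\nabla(V^{n-1}\Pi)$ equals $V^{-1}Be_2$ plus a multiple of $\nabla V$. This proves (ii) at the origin, and also for $x_1\ne0$, where $\partial_1V\ne0$. On the segment $x_1=0$, $0<x_2<1$, with primes denoting $\partial_2$, we have $\Pi'=-V^{-n}W$. Hence
\[
(V^{n-1}\Pi)'=V^{n-2}V'\,\Theta,\qquad\Theta:=(n-1)\Pi-\frac{V^{1-n}W}{V'},\qquad\Theta'=-\frac{V^{1-n}BV''}{V'^2}<0 .
\]
As $x_2\to1$ we have $\Pi\to0$ and $V/V'=\beta U/|U'|\to0$, while $V^{-n}W$ is bounded. So $\Theta\to0$, and therefore $\Theta>0$. By symmetry, (ii) follows.

The point $(\nabla V_j)^{-1}(\xi)$ minimizes $V_j-\xi\cdot x$, so it converges to $(\nabla V)^{-1}(\xi)$, locally uniformly in $\xi$. This gives $\Gamma_j\to\Gamma$. The computation for (ii) applies to $V_j$. For any $y<1$ we have $\Theta_j(y)\to\Theta(y)>0$, and $\Theta_j$ is decreasing, so $\Theta_j>0$ on $(0,y]$ for large $j$. This proves (iii).
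\end{proof}

\section{Convexity properties of positive solutions}\label{sec:convex}
From now on $u$ is an arbitrary positive solution on $\Omega$, and $\chi$ is given by \eqref{eq:chi}. Note that $\nabla\chi$ is Lipschitz on $\overline\Omega$. The convexity of $\Omega$ enters through the next lemma.

\begin{lemma}\label{lem:boundary}
Let $y\in\partial\Omega$ have an interior tangent disc and outer normal $\nu$. Every sequence $\rho\to0$ has a subsequence along which $u(y+\rho x)/\rho\to-g\,x\cdot\nu$ in $C^1_{loc}(\{x\cdot\nu<0\})$, for some $g>0$. Moreover, for each vector $e$, the function $e\cdot\nabla\chi$ is nondecreasing along every boundary arc along which $e\cdot x$ is nondecreasing.
\end{lemma}
\begin{proof}
A limit is a Lipschitz $p$-harmonic function on the half-plane which vanishes on its boundary. Its odd reflection is entire and Lipschitz, hence linear by the rescaled $C^{1,\alpha}$ estimate. Hopf's lemma gives $g>0$. By \eqref{eq:chi}, the maps $(\nabla\chi(y+\rho x)-\nabla\chi(y))/\rho$ then converge to a linear map which sends the unit tangent $t$ to $(g^p/p')t$. They are equi-Lipschitz, so the convergence holds up to the boundary. Almost every boundary point of a convex set has an interior tangent disc. Hence the derivative of the Lipschitz curve $\nabla\chi|_{\partial\Omega}$ is almost everywhere a positive multiple of $t$.
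\end{proof}

For a unit vector $e$, let $V_e$ and $\Gamma_e$ be obtained from $V$ and $\Gamma$ by the rotation taking $e_2$ to $e$. Consider
\[
Y_e=e\cdot\nabla\chi-v^{1-n}\,\Gamma_e(\nabla v).
\]
By Lemma \ref{lem:strip}(i), for each $\kappa>0$ the second term is bounded by $\kappa P^{1-1/n}+C_\kappa v^{1-n}$. So $Y_e(x)$ is continuous in $(e,x)\in S^1\times\overline\Omega$, with $Y_e=e\cdot\nabla\chi$ on $\partial\Omega$.

Let $x_0$ be a regular point. Exactly one homothetic copy $\tilde V$ of $V_e$ has the same value and gradient as $v$ at $x_0$. The two cannot coincide near $x_0$. Otherwise, by analytic continuation off the critical point of $\tilde V$, they would coincide on the intersection of their domains. Each blows up at the boundary of its domain, so $\Omega$ would be a strip. By F1, $v-\tilde V$ therefore has a lowest Taylor term $h$, of degree $k\ge2$.

The function $Y_e$ formed from $\tilde V$ is constant by \eqref{eq:Gamma}. The right-hand sides of \eqref{eq:chi} for $v$ and $\tilde V$ differ by $O(|x-x_0|^{k-1})$. Consequently
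\begin{equation}\label{eq:expansion}
Y_e(x)-Y_e(x_0)=-v(x_0)^{1-n}\,\nabla\Gamma_e(\nabla v(x_0))\cdot\nabla h(x-x_0)+O(|x-x_0|^k).
\end{equation}
By Lemma \ref{lem:strip}(ii) and F1, the leading term changes sign. So $Y_e$ has no local extremum at a regular point.

\begin{lemma}\label{lem:max}
For every open $D\Subset\Omega$, the maximum and the minimum of $Y_e$ over $\overline D$ are attained on $\partial D$.
\end{lemma}
\begin{proof}
We may take $e=e_2$, and we treat the maximum. Suppose that the set $M$ of maximum points is a compact subset of $D$. Then $\nabla v=0$ on $M$. Hence $\partial_2\chi=Y_e$ is constant on $M$, and $\nabla\partial_2\chi=Pe_2\ne0$ there. So $M$ lies locally in a $C^1$ curve whose tangent is horizontal at the points of $M$. A component $M_0$ of $M$ is therefore a point or a segment, and $u$ is constant on it.

Lemma \ref{lem:approx} provides $\ep_j$-solutions $v_j\to v$ in $C^1$ on a thin convex neighbourhood $O'\subset D$ of $M_0$. As $M_0$ is a component of the compact set $M$, there is an open set $D'$ with $M_0\subset D'\Subset O'$ and $M\cap\partial D'=\emptyset$. Let $\chi_j$ be the potential of $v_j$. With a suitable normalization, $Y^j=\partial_2\chi_j-v_j^{1-n}\Gamma_j(\nabla v_j)$ converges uniformly to $Y_e$. So for large $j$ its maximum over $\overline{D'}$ is attained only in $D'$.

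All points are regular for $v_j$, and $\nabla\Gamma_j(\nabla v_j)\ne0$ by Lemma \ref{lem:strip}(iii). At a maximum point of $Y^j$, the analogue of \eqref{eq:expansion} thus forces $v_j$ to coincide locally with a homothetic copy of $V_j$, and then $Y^j$ is locally constant. So the set of maximum points is nonempty, open and compact, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
Fix a regular point $x_0$ and put
\[
G_e^\pm=\{x\in\overline\Omega:\ \pm(Y_e(x)-Y_e(x_0))>0\}.
\]
By Lemma \ref{lem:max}, every component of $G_e^\pm$ meets $\partial\Omega$. By Lemma \ref{lem:boundary}, the sets $G_e^\pm\cap\partial\Omega$ are connected. So $Y_e-Y_e(x_0)$ has exactly two nodal domains in $\overline\Omega$. By F1 and F2 we must have $k=2$ in \eqref{eq:expansion}. Writing $S_e=D^2\tilde V(x_0)$, we obtain
\begin{equation}\label{eq:gradY}
0\ne\nabla Y_e(x_0)=-v^{1-n}(S-S_e)\nabla\Gamma_e(\xi),\qquad S_e>0,\qquad\tr A(S-S_e)=0 .
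\end{equation}

We claim that the loop $e\mapsto\nabla Y_e(x_0)$ has winding number $1$. Let $e=(\cos\theta,\sin\theta)$, and let $F_e$ be the face of $\overline\Omega$ on which $e\cdot x$ is maximal. By Lemmas \ref{lem:boundary} and \ref{lem:max}, $Y_e$ takes its maximum on all of $F_e$, so $F_e\subset G_e^+$. The point $x_0$ is joined to $\partial\Omega$ by a path in $G_e^-\cup\{x_0\}$. Hence $\arg(x-x_0)$ has a continuous branch on $G_e^+$, which we fix by requiring it to be within $\pi/2$ of $\theta$ on $F_e$. Let $\alpha(\theta)$ be its value on a short segment leaving $x_0$ in the direction $\nabla Y_e(x_0)$. A path in $G_e^+$ from this segment to $F_e$, together with a small relative neighbourhood of $F_e$, stays in $G_{e'}^+$ for $e'$ near $e$, and this neighbourhood contains $F_{e'}$. So $\alpha$ is a continuous argument of $\nabla Y_e(x_0)$. Since $\alpha(\theta+2\pi)=\alpha(\theta)+2\pi$, the claim follows.

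By Lemma \ref{lem:strip}(ii), $S_e\nabla\Gamma_e(\xi)$ is never a nonpositive multiple of $e$. As $S_e>0$, the loop $e\mapsto\nabla\Gamma_e(\xi)$ also has winding number $1$. Suppose now that $Sf\cdot f\le0$ for some $f\ne0$. Then all the matrices $S-S_e$ lie in the convex set of symmetric $Z$ with $\tr AZ=0$ and $Zf\cdot f<0$. Every such $Z$ has negative determinant. By \eqref{eq:gradY}, the loop $\nabla Y_e(x_0)$ would have winding number $-1$, a contradiction.

Thus $D^2v>0$ wherever $\nabla v\ne0$. Along any line, the derivative of $v$ is continuous and is locally increasing where it does not vanish, so it is nondecreasing. Hence $v$ is convex, and Lemma \ref{lem:strict} completes the proof.
\end{proof}

\section{Strict stability and uniqueness via nodal domains}\label{sec:stability}
Let $x_*$ be the critical point of $v$. Since $S\ge0$ and the eigenvalues of $A$ are comparable, \eqref{eq:v} gives $|A|\,|S|\le C$ near $x_*$. Also $S$ is locally integrable, by convexity. Hence, near $x_*$,
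\begin{equation}\label{eq:star}
|\nabla u|^{p-1}\le C|x-x_*|,\qquad|A|\,|\nabla N|\le C,\qquad|A|\,|\nabla N|^2\in L^1 .
\end{equation}

Let $h_\Omega$ be the support function of $\Omega$, and let $\mathcal C=\{(\zeta,t)\in\RR^2\times\RR:t<h_\Omega(\zeta)\}$. The map $\nabla v$ is a homeomorphism onto $\RR^2$, and $\sup_x(x\cdot\zeta-\lambda v(x))$ decreases strictly from $h_\Omega(\zeta)$ to $-\infty$ as $\lambda$ runs over $(0,\infty)$. It follows that $(\lambda,x)\mapsto\lambda N(x)$ is a homeomorphism of $(0,\infty)\times\Omega$ onto $\mathcal C$. It is a diffeomorphism for $x\ne x_*$, because
\begin{equation}\label{eq:det}
|\det(N,\partial_1N,\partial_2N)|=v\det S .
\end{equation}
We define a surface in $\RR^3$ and a convex function on $\RR^2$ by
\[
X=\big(Px-v^{1-n}\eta+(n-1)\nabla\chi,\ -P\big),\qquad k(\zeta)=(n-1)\max_{\partial\Omega}\zeta\cdot\nabla\chi .
\]

\begin{lemma}\label{lem:body}
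Let $h(\lambda N(x))=\lambda N(x)\cdot X(x)$ on $\mathcal C$, and $h(\zeta,t)=k(\zeta)$ off $\mathcal C$. Then $h$ is the support function of a convex body in $\RR^3$. For $x\ne x_*$,
\begin{equation}\label{eq:II}
D^2h(\partial_iN,\partial_jN)=v^{1-n}\det S\,(\adj A)_{ij}.
\end{equation}
\end{lemma}
\begin{proof}
From \eqref{eq:v} and \eqref{eq:chi} we get
\[
dX=(x,-1)\,dP+\big(v^{1-n}\adj(AS)\,dx,\ 0\big).
\]
By \eqref{eq:gradP}, $N\cdot dX=0$, so $\nabla h=X$ on $\mathcal C$. Since $\partial_jN=(Se_j,x\cdot Se_j)$, formula \eqref{eq:II} follows. Thus $h$ is $C^1$ on $\mathcal C$ with nonnegative Hessian off one ray, and so it is locally convex on $\mathcal C$.

Suppose that $\lambda N(x)$ tends to $(\zeta,t)\in\partial\mathcal C$. Then $\lambda(h_\Omega(\xi)-x\cdot\xi)+\lambda v\to0$, and both terms are nonnegative. So $\lambda v\to0$, and every limit point $y$ of $x$ maximizes $\zeta\cdot y$ on $\overline\Omega$. Now $N\cdot X=(n-1)\xi\cdot\nabla\chi-v^{1-n}W$, and $v^{-n}W$ is bounded. Lemma \ref{lem:boundary} therefore gives $h\to k(\zeta)$, so $h$ is continuous on $\RR^3$.

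As $\partial_th=-P<0$ on $\mathcal C$, we have $h(\zeta,t)\ge k(\zeta)$ everywhere. So at points outside $\mathcal C$ a linear function supporting $k$ also supports $h$. A continuous function with a local supporting affine function at every point is convex.
\end{proof}

For smooth functions $f,g$ on $S^2$, extended to be homogeneous of degree one, let $\E(f,g)$ be $-6$ times the mixed volume of $f$, $g$ and $h$. Approximating $h$ by smooth support functions, one has
\begin{equation}\label{eq:E}
\E(f,g)=-\int_{S^2}g\,\tr\big(\mathcal M(\nabla^2f+fI)\big)=\int_{S^2}\mathcal M\nabla f\cdot\nabla g-fg\,\tr\mathcal M,
\end{equation}
where $\mathcal M=\adj(\nabla^2h+hI)$ is a finite, nonnegative, matrix-valued measure. We write $\E(f)=\E(f,f)$. Clearly $\E(\ell,\cdot)=0$ for linear $\ell$. Minkowski's quadratic inequality \cite{Schneider} states that $\E(f,1)^2\ge\E(f)\E(1)$ for support functions $f$. It extends to all smooth $f$ by adding a large constant. Since $\E(1)<0$, \emph{there is no two-dimensional space on which $\E$ is negative definite}.

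Let $\HH$ be the Hilbert space of functions $\psi\in H^1_{loc}(\Omega\setminus\{x_*\})$ for which both terms of the second variation
\[
Q(\psi)=\int_\Omega v^{-n}A\nabla\psi\cdot\nabla\psi-n\int_\Omega P\,\psi^2/v^2
\]
are finite. Let $\mathcal T$ consist of the functions with compact support in $\Omega$ that are smooth off $x_*$ and agree near $x_*$ with a linear function of $N$. By \eqref{eq:star}, $\mathcal T\subset\HH$. Each $\psi\in\mathcal T$ can be written as $f(N)$, with $f$ smooth on $S^2$ and supported in $\mathcal C$.

\begin{lemma}\label{lem:dense}
The space $\mathcal T$ is dense in $\HH$. If $\psi=f(N)\in\mathcal T$, then $\E(f,g)=\int_\Omega g(N)L\psi$ for every smooth $g$, and $\E(f)=Q(\psi)$.
\end{lemma}
\begin{proof}
Since $LN=0$ and $f$ is homogeneous, $L\psi=-v^{-n}\sum A_{ij}D^2f(\partial_iN,\partial_jN)$. This function has compact support in $\Omega\setminus\{x_*\}$. Let $\hat f$ and $\hat h$ be the matrices of $D^2f$ and $D^2h$ on the vectors $\partial_iN$. In the coordinates $x$, the first integral in \eqref{eq:E} has density
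\[
g(N)\,\tr(\hat f\adj\hat h)\,/\,|\det(N,\partial_1N,\partial_2N)| .
\]
Indeed, this is clear when $|N|=1$, and the expression does not change when $N$ is multiplied by a positive function. Now \eqref{eq:det} and \eqref{eq:II} give the first identity. The second follows by integration by parts, with no contribution from $x_*$ by \eqref{eq:star}.

For density, multiplication by cutoff functions of $(\log v)/j$ reduces us to compact support, because $v^{-n}A\xi\cdot\xi\le CP$. By truncation, a partition of unity and mollification, it remains to treat a bounded $\psi$ supported near $x_*$. If $p\ge2$, then $A$ is bounded there, and logarithmic cutoffs remove $x_*$ from the support.

If $p<2$, then $A\ge cI$ there. The third component $N_3$ does not vanish near $x_*$, and $w=\psi/N_3$ has finite energy. Hence there are circles shrinking to $x_*$ on which the range $J$ of $w$ has length tending to zero. Truncate $w$ to $J$ inside such a circle, and compose the result with $s\mapsto\int_0^s\mathbf 1_{\RR\setminus J}$. The new functions are constant near $x_*$. They converge to $w$ boundedly and in energy, since $\nabla w=0$ almost everywhere on each level set of $w$. Multiplying by $N_3$ and mollifying away from $x_*$ completes the proof.
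\end{proof}

A direct computation gives $vLv=-\beta p\,u^q$. Let $A_u$ be the Hessian of $|z|^p/p$ at $z=\nabla u$, so that $v^{2-n}A=\beta^2u^2A_u$. Integrating by parts on $\mathcal T$ and using density, we get for $vw\in\HH$
\begin{equation}\label{eq:ground}
Q(vw)=\beta^2\Big(\int_\Omega u^2A_u\nabla w\cdot\nabla w-(q-p)\int_\Omega u^qw^2\Big).
\end{equation}
In particular $v\in\HH$ and $Q(v)<0$. We come to the nodal space argument.

\begin{lemma}\label{lem:positive}
If $\psi=vw\in\HH$ is nonzero and $\int_\Omega u^qw=0$, then $Q(\psi)>0$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:dense}, $Q$ is not negative definite on any plane. So $Q\ge0$ on the $Q$-orthogonal complement of $v$, which contains $\psi$ by \eqref{eq:ground}. Suppose $Q(\psi)=0$. Then $Q(\psi,\cdot)=0$ on $\HH$, so $L\psi=0$ and $\psi$ is analytic in $\Omega\setminus\{x_*\}$. Fix $x_0\ne x_*$ and a small disc $D_0$ around it. By \eqref{eq:det} there is a linear function $\ell$ such that $\psi-\ell(N)$ vanishes at $x_0$ together with its gradient. We claim that $\psi\equiv\ell(N)$.

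If not, F1 gives four segments from $x_0$ in $D_0$ on which $\psi-\ell(N)$ has alternating signs. Choose $f_j(N)\in\mathcal T$ converging to $\psi$ in $\HH$ and equal to $\psi$ on $D_0$. Put $g_j=f_j-\ell$, a smooth function on the whole sphere. By F2, three of the segments correspond to distinct nodal domains $D_j^1,D_j^2,D_j^3$ of $g_j$ on $S^2$. Along a subsequence these are the same three segments.

Let $T_j$ be smooth and zero near $0$, with $0\le T_j'\le1$. For $i=1,2$ set $z_j^i=T_j(g_j)\mathbf 1_{D_j^i}$ on $S^2$. These are smooth functions with disjoint supports. If $T_j$ is uniformly close enough to the identity, then \eqref{eq:E} and $T_j'^2\le T_j'$ give
\begin{equation}\label{eq:pieces}
\E(z_j^1,z_j^2)=0,\qquad\E(z_j^i)\le\E(g_j,z_j^i)+o(1)=\E(f_j,z_j^i)+o(1).
\end{equation}
Fix $f_0(N)\in\mathcal T$ with $\E(f_0)=-1$, and let $\Lambda=\E(f_0,\cdot)$. By Minkowski's inequality the form $\E_+=\E+\Lambda^2$ is nonnegative. Lemma \ref{lem:dense} gives $\Lambda(f_j)\to0$ and $\E_+(f_j)\to0$. It also shows that $\Lambda(z_j^i)$ is bounded, because $|z_j^i|\le|g_j|$. By the Cauchy--Schwarz inequality,
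\[
|\E(f_j,z_j^i)|\le o(1)\big(1+\E_+(z_j^i)^{1/2}\big).
\]
Inserting this in \eqref{eq:pieces}, we find first that $\E_+(z_j^i)$ is bounded, and then that $\E(z_j^i)\le o(1)$.

Now choose $z_j=\alpha_j^1z_j^1+\alpha_j^2z_j^2$ in the nodal space, with $(\alpha_j^1,\alpha_j^2)$ a unit vector and $\Lambda(z_j)=0$. Then $\E_+(z_j)\to0$, so $\E(f,z_j)\to0$ for every fixed $f$. By Lemma \ref{lem:dense}, a weak limit $z$ of the bounded functions $z_j(N)$ on $D_0$ solves $Lz=0$, and is therefore analytic. But $z$ vanishes near the points of the third segment. Near the points of one of the other two it is a nonzero multiple of $\psi-\ell(N)$. This contradiction proves the claim.

Thus $w=-(b+\sigma x)\cdot\nabla u/(\beta u)-\sigma$ for some $(b,\sigma)$, and $\int Pw^2<\infty$. Let $y$ be as in Lemma \ref{lem:boundary}. Unless $(b+\sigma y)\cdot\nu=0$, the integral of $Pw^2$ over the disc of centre $y-\rho\nu$ and radius $\rho/2$ has a positive limit along a sequence $\rho\to0$, which is impossible. So $(b+\sigma y)\cdot\nu=0$ almost everywhere on $\partial\Omega$. The divergence theorem gives $\sigma=0$, and then $b=0$. Hence $\psi=0$.
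\end{proof}

For $p\ne2$, positivity of $Q$ does not by itself give minimality in $W_0^{1,p}$. We pass from one to the other by an expansion in the spirit of \cite{FZ}.

\begin{lemma}\label{lem:localmin}
There is no sequence of nonnegative functions $u_j\ne u$ converging to $u$ in $W_0^{1,p}(\Omega)$ with $\|u_j\|_q=\|u\|_q$ and $\|\nabla u_j\|_p\le\|\nabla u\|_p$.
\end{lemma}
\begin{proof}
Suppose there is one, and write $u_j=(1+\varphi)u$, omitting the index on $\varphi$. Let
\[
G(\varphi)=\tfrac pq\big((1+\varphi)^q-1\big)-\big((1+\varphi)^p-1\big),\qquad t^2=\int u^qG(\varphi)=\int u^q-u^{q-p}u_j^p .
\]
On $[-1,\infty)$ we have $G\asymp\varphi^2(1+|\varphi|)^{q-2}$, and $G\sim\frac12p(q-p)\varphi^2$ at $0$. So $0<t\to0$. At the cost of an error $o(t^2)$ in the energy, we may assume that $u_j$ is Lipschitz with compact support. Then \eqref{eq:picone} gives
\begin{equation}\label{eq:B}
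\int\mathcal B\big((1+\varphi)\nabla u,u\nabla\varphi\big)\le(1+o(1))t^2 .
\end{equation}

\emph{An a priori bound.} Put $s=u|\nabla\varphi|/|\nabla u|$ and $\omega(s)=s^2(1+s)^{p-2}$. If $s\ge c|\varphi|$, then $1+\varphi+s\asymp1+s$, with constants depending on $c$. Hence, for every $\kappa>0$,
\[
\int|\nabla u|^p\omega(s)\le C_\kappa t^2+\kappa\int|\nabla u|^p\omega(|\varphi|).
\]
Testing \eqref{eq:LE} with $u\,\omega(|\varphi|)$ and using $\omega'(r)s\le\frac12\omega(r)+C\omega(s)$, we also get $\int|\nabla u|^p\omega(|\varphi|)\le Ct^2+C\int|\nabla u|^p\omega(s)$. Together these give
\begin{equation}\label{eq:hardy}
\int|\nabla u|^p\big(\omega(|\varphi|)+\omega(s)\big)\le Ct^2 .
\end{equation}
Fix $\theta\in(0,\frac14)$ and let $z=u(|\varphi|-\theta/2)_+$. By \eqref{eq:hardy}, $\int|\nabla z|^p\le C_\theta t^2$. The Sobolev inequality then yields
\begin{equation}\label{eq:large}
\int_{\{|\varphi|>\theta\}}u^qG(\varphi)\le C_\theta\int z^q\le C_\theta t^{2q/p}=o(t^2).
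\end{equation}

\emph{Compactness.} Let $w_j=\min(\varphi,1)/t$, so that $\int Pw_j^2\le C$. Consider a compact subset of $\Omega\setminus\{x_*\}$. By \eqref{eq:hardy}, $\nabla w_j$ is bounded in $L^2$ on the part where $|\varphi|,s\le\theta$, and tends to zero in $L^1$ on the rest. The planar inequality $\|f-\bar f\|_2\le C\|\nabla f\|_1$, applied on small squares, shows that a subsequence converges in $L^2_{loc}(\Omega\setminus\{x_*\})$ to some $w\in H^1_{loc}$, with $\int Pw^2<\infty$.

The convergence holds in $L^2(u^qdx)$. No mass escapes to $\partial\Omega$, because $u^q/P=1/B\to0$ there. Near $x_*$, test \eqref{eq:LE} with $u\gamma w_j^2$, where $\gamma$ is a standard cutoff between the discs $D_\rho$ and $D_{2\rho}$ centred at $x_*$. Use \eqref{eq:star}, \eqref{eq:hardy} and the inequality $rs\le\kappa\omega(s)+C_\kappa r^2$, valid for $0\le r\le1$. This gives
\[
\limsup_j\int_{D_\rho}w_j^2\le C\kappa+C_\kappa\sup_{D_{2\rho}}|\nabla u|^p+C\int_{D_{2\rho}\setminus D_\rho}w^2,
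\]
which can be made arbitrarily small.

\emph{The limit.} By \eqref{eq:large}, letting $\theta\to0$, we get $\frac12p(q-p)\int u^qw^2=1$. The constraint on $\|u_j\|_q$ gives $\int u^qw_j=O(t)$, so $\int u^qw=0$. Where $|\varphi|,s\le\theta$, the integrand in \eqref{eq:B} is at least $(1-C\theta)\frac p2u^2A_u\nabla\varphi\cdot\nabla\varphi$. Weak lower semicontinuity therefore gives $\frac p2\int u^2A_u\nabla w\cdot\nabla w\le1$. So $0\ne vw\in\HH$, and $Q(vw)\le0$ by \eqref{eq:ground}. This contradicts Lemma \ref{lem:positive}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
Consider $J(w)=\int|\nabla w|^p$ on the $C^1$ manifold $\mathcal S=\{w\in W_0^{1,p}(\Omega):\int w_+^q=1\}$. Since $q<p^*$, $J$ attains its minimum and satisfies the Palais--Smale condition. Its critical points are exactly the normalized positive solutions, and distinct positive solutions are not proportional. By Lemma \ref{lem:localmin}, applied to positive parts, every critical point $w$ is a strict local minimizer.

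Moreover, for small $\rho$ the infimum of $J$ over the points of $\mathcal S$ at distance $\rho$ from $w$ exceeds $J(w)$. Otherwise a minimizing sequence would converge weakly to $w$ with convergence of norms, hence strongly.

Suppose there are two critical points. They are joined by a path in $\mathcal S$, and the mountain pass level $c$ between them exceeds both of their energies. The critical points at level $c$ form a compact set of strict local minimizers, hence a finite set, possibly empty. Paths whose maximum is close to $c$ cannot enter fixed small balls around these points. The deformation lemma \cite[Lemma 3.7]{Ghoussoub} pushes such a path below level $c$, a contradiction.
\end{proof}

\section{A nodal domain theorem for the Lane--Emden eigenfunctions}\label{sec:nodal}
We call the critical points of $\mathcal R$ on $W_0^{1,p}(\Omega)\setminus\{0\}$ eigenfunctions, and its critical values eigenvalues. The variational eigenvalues are $\lambda_k=\inf_K\max_K\mathcal R$, where $K$ runs over the compact symmetric sets of Krasnoselskii genus at least $k$. For $q=p$, only first eigenfunctions have constant sign, and bounds on nodal counts are surveyed in \cite{Bobkov}. For $q>p$ a general domain can carry positive eigenfunctions above $\lambda_1$; see \cite{BF} for $p=2$. Theorem \ref{thm:unique} excludes this on convex planar domains, and the argument of \cite{TH} then gives the following.

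\begin{theorem}\label{thm:nodal}
Let $\Omega\subset\RR^2$ be bounded, open and convex, and let $1<p<q<p^*$. Then $\lambda_1$ is simple, $\lambda_1<\lambda_2$, and there is no eigenvalue in $(\lambda_1,\lambda_2)$. An eigenfunction with eigenvalue $\lambda\in(\lambda_1,\lambda_k]$ has at least $2$ and at most $k$ nodal domains. In particular, every eigenfunction of $\lambda_2$ has exactly two.
\end{theorem}
\begin{proof}
An eigenfunction of constant sign is a multiple of the solution of \eqref{eq:LE}, and minimizers of $\mathcal R$ have constant sign. So $\lambda_1$ is simple, and eigenfunctions of all other eigenvalues change sign. If $\lambda_2=\lambda_1$, the normalized minimizers would form a set of genus at least two, whereas there are only two of them.

Let $u$ be an eigenfunction with eigenvalue $\lambda$ and $\|u\|_q=1$. Let $D_1,\dots,D_k$ be some of its nodal domains, and put $m_i=\int_{D_i}|u|^q$. Testing the equation with $u\mathbf 1_{D_i}$ gives $\int_{D_i}|\nabla u|^p=\lambda m_i$. On the nodal space, H\"older's inequality yields
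\[
\mathcal R\Big(\sum_{i=1}^k\alpha_iu\mathbf 1_{D_i}\Big)=\lambda\,\frac{\sum|\alpha_i|^pm_i}{(\sum|\alpha_i|^qm_i)^{p/q}}\le\lambda\Big(\sum_{i=1}^km_i\Big)^{1-p/q}.
\]
The unit sphere of this space has genus $k$. So $\lambda_k\le\lambda$, with strict inequality if $u$ has a further nodal domain. This gives the upper bound, and the case $k=2$ gives the gap.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AY} Adimurthi and S.~L. Yadava. An elementary proof of the uniqueness of positive radial solutions of a quasilinear Dirichlet problem. \emph{Arch. Rational Mech. Anal.} 127, 1994.
\bibitem{AH} W. Allegretto and Y.~X. Huang. A Picone's identity for the $p$-Laplacian and applications. \emph{Nonlinear Anal.} 32, 1998.
\bibitem{Bobkov} V. Bobkov. On Pleijel-type nodal domain bounds for the $p$-Laplacian. arXiv:2606.31305, 2026.
\bibitem{BMS} W. Borrelli, S. Mosconi and M. Squassina. Uniqueness of the critical point for solutions of some $p$-Laplace equations in the plane. \emph{Rend. Lincei Mat. Appl.} 34, 2023.
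\bibitem{BF} L. Brasco and G. Franzina. An overview on constrained critical points of Dirichlet integrals. \emph{Rend. Semin. Mat. Univ. Politec. Torino} 78, 2020.
\bibitem{BL} L. Brasco and E. Lindgren. Uniqueness of extremals for some sharp Poincar\'e--Sobolev constants. \emph{Trans. Amer. Math. Soc.} 376, 2023.
\bibitem{CF} L.~A. Caffarelli and A. Friedman. Convexity of solutions of semilinear elliptic equations. \emph{Duke Math. J.} 52, 1985.
\bibitem{Cheng} S.-Y. Cheng. Eigenfunctions and nodal sets. \emph{Comment. Math. Helv.} 51, 1976.
\bibitem{DGP} L. Damascelli, M. Grossi and F. Pacella. Qualitative properties of positive solutions of semilinear elliptic equations in symmetric domains via the maximum principle. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 16, 1999.
\bibitem{Dancer} E.~N. Dancer. The effect of domain shape on the number of positive solutions of certain nonlinear equations. \emph{J. Differential Equations} 74, 1988.
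\bibitem{DGIP} F. De Marchis, M. Grossi, I. Ianni and F. Pacella. Morse index and uniqueness of positive solutions of the Lane--Emden problem in planar domains. \emph{J. Math. Pures Appl.} 128, 2019.
\bibitem{DS} J.~I. D\'iaz and J.~E. Sa\'a. Existence et unicit\'e de solutions positives pour certaines \'equations elliptiques quasilin\'eaires. \emph{C. R. Acad. Sci. Paris} 305, 1987.
\bibitem{Duren} P. Duren. \emph{Harmonic Mappings in the Plane}. Cambridge University Press, 2004.
\bibitem{FZ} A. Figalli and Y.~R.-Y. Zhang. Sharp gradient stability for the Sobolev inequality. \emph{Duke Math. J.} 171, 2022.
\bibitem{GM} J.~A. G\'alvez and P. Mira. Uniqueness of immersed spheres in three-manifolds. \emph{J. Differential Geom.} 116, 2020.
\bibitem{Ghoussoub} N. Ghoussoub. \emph{Duality and Perturbation Methods in Critical Point Theory}. Cambridge University Press, 1993.
\bibitem{GG} M. Giaquinta and E. Giusti. On the regularity of the minima of variational integrals. \emph{Acta Math.} 148, 1982.
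\bibitem{GNN} B. Gidas, W.-M. Ni and L. Nirenberg. Symmetry and related properties via the maximum principle. \emph{Comm. Math. Phys.} 68, 1979.
\bibitem{HW} P. Hartman and A. Wintner. On the local behavior of solutions of non-parabolic partial differential equations. \emph{Amer. J. Math.} 75, 1953.
\bibitem{Izm} I. Izmestiev. The Colin de Verdi\`ere number and graphs of polytopes. \emph{Israel J. Math.} 178, 2010.
\bibitem{KS} N. Kamburov and B. Sirakov. Uniform a priori estimates for positive solutions of the Lane--Emden equation in the plane. \emph{Calc. Var. Partial Differential Equations} 57, 2018.
\bibitem{Kawohl} B. Kawohl. \emph{Rearrangements and Convexity of Level Sets in PDE}. Lecture Notes in Math. 1150, Springer, 1985.
\bibitem{LV} K.-A. Lee and J.~L. V\'azquez. Parabolic approach to nonlinear elliptic eigenvalue problems. \emph{Adv. Math.} 219, 2008.
\bibitem{Lieberman} G.~M. Lieberman. Boundary regularity for solutions of degenerate elliptic equations. \emph{Nonlinear Anal.} 12, 1988.
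\bibitem{Lin} C.-S. Lin. Uniqueness of least energy solutions to a semilinear elliptic equation in $\RR^2$. \emph{Manuscripta Math.} 84, 1994.
\bibitem{Lovasz} L. Lov\'asz. Steinitz representations of polyhedra and the Colin de Verdi\`ere number. \emph{J. Combin. Theory Ser. B} 82, 2001.
\bibitem{Schneider} R. Schneider. \emph{Convex Bodies: The Brunn--Minkowski Theory}. Second edition, Cambridge University Press, 2014.
\bibitem{SvH} Y. Shenfeld and R. van Handel. The extremals of Minkowski's quadratic inequality. \emph{Duke Math. J.} 171, 2022.
\bibitem{Tolksdorf} P. Tolksdorf. Regularity for a more general class of quasilinear elliptic equations. \emph{J. Differential Equations} 51, 1984.
\bibitem{Trudinger} N.~S. Trudinger. On Harnack type inequalities and their application to quasilinear elliptic equations. \emph{Comm. Pure Appl. Math.} 20, 1967.
\bibitem{TH} F. Tudisco and M. Hein. A nodal domain theorem and a higher-order Cheeger inequality for the graph $p$-Laplacian. \emph{J. Spectr. Theory} 8, 2018.
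\bibitem{Vazquez} J.~L. V\'azquez. A strong maximum principle for some quasilinear elliptic equations. \emph{Appl. Math. Optim.} 12, 1984.
\end{thebibliography}
\end{document}
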